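\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\M}{\overline{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}

\title{Twisted moduli spaces of curves are hyperbolic from order seven on}
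\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every positive genus, the moduli space of stable curves with an orbifold structure of order $r$ along its boundary is Kobayashi hyperbolic if and only if $r\geq 7$. More generally, a holomorphic family of stable curves over $\C$ whose nodes all have thickness at least $7$ is isotrivial. We also show that the universal cover of this orbifold is Stein for every $r\geq 7$, even or odd. This gives the Shafarevich conjecture for the surfaces of Bogomolov--Katzarkov type with stable fibers, at all these orders. The proof uses Hodge structures on conformal blocks.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Nadel \cite{Nad}, it has been a problem to determine how much ramification along the boundary makes a compactified moduli space hyperbolic. For families of curves, the same ramification was used by Bogomolov and Katzarkov \cite{BK} to propose counterexamples to the Shafarevich conjecture on holomorphic convexity. Most of these were ruled out by Eyssidieux and Funar \cite{EF}.

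In this paper, we solve the first problem for the Deligne--Mumford moduli spaces: the answer is $7$, whatever the positive genus. We then prove holomorphic convexity in the whole hyperbolic range.

\subsection{Twisted moduli spaces and thick families}

Throughout, $2g-2+n>0$. Let $\cM_{g,n}$ be the stack of stable $n$-pointed complex curves of genus $g$, and $\M_{g,n}$ its coarse space. The \emph{twisted moduli space} $\cM_{g,n}(r)$ is obtained by extracting an $r$-th root of each local branch of the boundary. Its coarse space is again $\M_{g,n}$. Its fundamental group is the quotient of the pure mapping class group $\PMod_{g,n}$ by the $r$-th powers of all Dehn twists.

\begin{definition}
Consider a holomorphic family of stable curves over a Riemann surface. Near a node of the fiber over $z_0$, it has an equation $xy=\varphi(z)$. The \emph{thickness} of the node is the order of vanishing of $\varphi$ at $z_0$, which is infinite if $\varphi=0$. The family is \emph{$m$-thick} if every node of every fiber has thickness at least $m$. It is \emph{isotrivial} if its classifying map to $\M_{g,n}$ is constant.
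\end{definition}

A map to $\cM_{g,n}(r)$ gives a family whose finite thicknesses are multiples of $r$. Being $r$-thick is the weaker condition used in Campana's theory of orbifolds (see \cite{CW}). We call $\cM_{g,n}(r)$ \emph{Kobayashi hyperbolic} if chains of holomorphic discs in this stack define a distance on $\M_{g,n}$.

\subsection{Hyperbolicity}

Let $\DD$ be the unit disc with its Poincar\'e metric.

\begin{theorem*}[\ref{hyperbolic} and \ref{sharp}]
There is a continuous distance on $\M_{g,n}$ for which the classifying map of every $7$-thick family over $\DD$ is distance decreasing. In particular, every $7$-thick family over $\C$ is isotrivial.

For $g\geq1$, the number $7$ cannot be lowered, and $\cM_{g,n}(r)$ is Kobayashi hyperbolic if and only if $r\geq7$.
\end{theorem*}

For $(g,n)=(1,1)$, this is the hyperbolicity of the triangle orbifold $(2,3,7)$. In higher genus, the earlier results that we know go through abelian varieties with level structure \cite{Nad,Rou,Bru}. They need a level that grows with $g$, and they say nothing about entire curves inside the boundary. For \emph{algebraic} families with smooth general fiber, one also has the canonical class inequalities of surface theory (see \cite{Tan}), which do not apply to transcendental families.

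For $(g,n)\neq(1,1)$, the $6$-thick families that show sharpness lie in the boundary. For families with a smooth fiber, we prove that thickness $5$ already forces isotriviality. We do not claim that this second bound is optimal.

\subsection{The Shafarevich conjecture}

\begin{theorem*}[\ref{stein}]
For every $r\geq7$ and every $(g,n)$, the complex space underlying the universal cover of $\cM_{g,n}(r)$ is Stein.
\end{theorem*}

The consequence for the surfaces of \cite{BK} is Corollary~\ref{BKcor}. The closest earlier work is \cite{EF}. The idea of studying these universal covers through quantum representations comes from there, and we claim no novelty for this second theorem at the orders, notably the odd ones, where the usual $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ representations suffice. They do not always suffice. For $r=8$ and $r=12$, those that kill the $r$-th powers of Dehn twists have finite image. For $r=10$, they have finite monodromy along a moving elliptic tail.

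\subsection{Outline of the proof}

For each $r\geq7$, we construct a variation of Hodge structure on $\cM_{g,n}(r)$ with unbounded monodromy along every complete curve.

We start from the $\mathrm{SU}(2)$ conformal blocks of level $r-2$, at all Galois conjugate roots of unity. They carry Hodge structures by a theorem of Godfard, which rests on Ocneanu rigidity. Dehn twists act on them with order up to $4r$. To bring the order down to $r$, we pass to the commutant of the finite group behind the spin and cohomological refinements of \cite{BHMV}.

Monodromy along a curve is bounded exactly when a certain nef divisor has degree zero on it. Results of Gibney--Keel--Morrison and Keel--McKernan on nef divisors then reduce the problem to the four-holed sphere and the one-holed torus. There we compute, in the spirit of Funar \cite{Fun} and Masbaum \cite{Mas}.

For $r=7$ the monodromy is discrete, so the period map is finite. The Hodge metric stays bounded along any $7$-thick family, and the Ahlfors--Schwarz lemma gives hyperbolicity. The Stein property follows from the reductive case of the Shafarevich conjecture.

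\subsection{Organization of the paper}

Section~\ref{sectionreps} constructs the local systems. Section~\ref{sectioncurves} proves that their monodromy along curves is unbounded. Section~\ref{sectionhyp} treats hyperbolicity, and Section~\ref{sectionstein} universal covers.

\section{Local systems on twisted moduli spaces}\label{sectionreps}

\subsection{Twisted moduli spaces}

Let $C$ be a stable curve with $k$ nodes. Its deformation space has coordinates $(t_1,\dots,t_k,w)$, where the $i$-th node deforms as $xy=t_i$. A chart of $\cM_{g,n}(r)$ at $C$ has coordinates $(s_1,\dots,s_k,w)$, with $s_i^r=t_i$. Its group is an extension of $\mathrm{Aut}(C)$ by $\mu_r^k$, and the generators of $\mu_r^k$ correspond to the Dehn twists about the vanishing cycles. The result is a smooth proper Deligne--Mumford stack \cite{Chi}.

By a \emph{curve in} a projective variety $X$ we mean a nonconstant morphism $B\to X$, with $B$ a smooth connected projective curve. If $X$ is the coarse space of a proper Deligne--Mumford stack, the morphism lifts to the stack after $B$ is replaced by a finite cover. We make such replacements without comment.

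\subsection{The $\mathrm{SU}(2)$ representations}

Fix $r\geq5$ and a primitive $4r$-th root of unity $A$, and put $q=A^4$. Every primitive $r$-th root of unity $q$ arises in this way. The Kauffman bracket at $A$ defines a modular category with colors $0,\dots,r-2$. A triple $(i,j,l)$ is \emph{admissible} if it satisfies the triangle inequalities and $i+j+l$ is even and at most $2r-4$. In particular $(2,2,2)$ is admissible.

For each coloring $\lambda$ of the marked points, we get a projective representation of $\PMod_{g,n}$ on a space $V_g(\lambda)$, a quotient of the skein module of a handlebody. We use the following standard facts \cite{BHMV,Tur}.

\begin{enumerate}
\item[(Q1)] Cutting along a multicurve decomposes $V_g(\lambda)$ as a direct sum, over the colorings of the multicurve, of the tensor products of the spaces of the pieces. This is projectively equivariant for the mapping classes of the pieces. A pair of pants gives a line if its colors are admissible, and $0$ otherwise.
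\item[(Q2)] The Dehn twist $T_\gamma$ acts on the summand where $\gamma$ has color $i$ by $\theta_i=(-1)^iA^{i(i+2)}$. Thus $\theta_{i+2}/\theta_i=q^{i+2}$.
\item[(Q3)] Adding a copy of $\gamma$ colored $j$ defines an operator $Z^j_\gamma$. Mapping classes conjugate these operators as they permute the curves. On the summand where $\gamma$ has color $i$, the operator $Z^{r-2}_\gamma$ is $(-1)^{r+i}$.
\item[(Q4)] There is a nondegenerate, possibly indefinite, Hermitian form for which the decompositions of (Q1) are orthogonal and mapping classes lift to isometries.
\end{enumerate}

Coloring a pants decomposition by $2$ shows that $V_g(2,\dots,2)\neq0$ for every $(g,n)$. We write $\EE_g(\lambda)=\End V_g(\lambda)$. This is a linear representation of $\PMod_{g,n}$, and by (Q2) a local system on $\cM_{g,n}(4r)$. It is defined over $\Q(A)$, and Galois conjugation amounts to changing $A$.

\subsection{Hodge structures}

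\begin{theorem}[Godfard \cite{God1,God2}]\label{hodge}
The conformal blocks of a modular fusion category underlie polarized complex variations of Hodge structure on twisted moduli spaces. In particular, $\EE_g(\lambda)$ underlies such a variation on $\cM_{g,n}(4r)$.
\end{theorem}

We abbreviate ``polarized complex variation of Hodge structure'' to VHS. By \cite[\S1]{Del}, the local system of a VHS on a smooth projective variety is semisimple. Each irreducible constituent carries a VHS, unique up to shift, and the given VHS is the sum of these, tensored with constant Hodge structures. The same holds on our stacks. Indeed, it follows from semisimplicity and the theorem of the fixed part, and both can be checked on a smooth projective variety surjecting onto the stack.

Call a representation \emph{bounded} if its image is relatively compact.

\begin{lemma}\label{griffiths}
Let $\LL$ be a VHS on $\cM_{g,n}(R)$. There is a nef $\Q$-divisor class $D_\LL$ on $\M_{g,n}$ such that, for each curve $B$ in $\M_{g,n}$, the following are equivalent:
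\begin{enumerate}
\item $D_\LL\cdot B=0$;
\item the period map of $\LL$ is locally constant along $B$;
\item the monodromy of $\LL$ along $B$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $D_\LL=\sum_pc_1(F^p)$, where $F$ is the Hodge filtration. Its curvature form is semipositive, and vanishes exactly on the kernel of the differential of the period map \cite[\S7]{Gri}. This gives nefness and (1)$\Leftrightarrow$(2). Under (2) the Hodge metric is flat along $B$, whence (3). Under (3) the irreducible constituents of $\LL|_B$ are unitary. By uniqueness, each has a single Hodge type, whence (2).
\end{proof}

In particular, condition (3) does not depend on the finite cover of $B$ or on the lift to the stack.

\subsection{The commutant of the parity operators}

For a simple closed curve $\gamma$, put $\eps_\gamma=(-1)^rZ_\gamma^{r-2}$. This operator is $(-1)^i$ where $\gamma$ has color $i$. In a handlebody where $\gamma$ bounds a disc, it records the parity of the number of strands crossing the disc. Hence
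\begin{equation}\label{sign}
\eps_\gamma Z_\delta^j=(-1)^{j\,|\gamma\cap\delta|}Z^j_\delta\,\eps_\gamma .
\end{equation}
So the $\eps_\gamma$ are involutions that commute up to sign. They generate a linear group $Q$ of exponent dividing $4$, which is finite by Burnside's theorem. Mapping classes normalize $Q$.

\begin{definition}
Let $\KK_g(\lambda)\subset\EE_g(\lambda)$ be the subrepresentation formed by the endomorphisms that commute with $Q$.
\end{definition}

\begin{proposition}\label{commutant}
The representation $\KK_g(\lambda)$ underlies a VHS on $\cM_{g,n}(r)$. If a subgroup of $\PMod_{g,n}$ is unbounded on $\EE_g(\lambda)$, then it is unbounded on $\KK_g(\lambda)$.
\end{proposition}

\begin{proof}
Modulo $4$, the number $i(i+2)$ is $0$ for even $i$ and $-1$ for odd $i$. So $\theta_i^r$ depends only on the parity of $i$, and $T_\gamma^r$ is a linear combination of $1$ and $\eps_\gamma$. It therefore acts trivially on $\KK_g(\lambda)$.

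As a sub-local system of $\EE_g(\lambda)$, the representation $\KK_g(\lambda)$ underlies a VHS on $\cM_{g,n}(4r)$. In a chart, its period map is invariant under the subgroup $\mu_4^k\subset\mu_{4r}^k$, which is generated by $r$-th powers of twists. Hence the VHS descends to $\cM_{g,n}(r)$.

Now let $G$ be a subgroup that is bounded on $\KK_g(\lambda)$. After passing to finite index, $G$ commutes with $Q$. Write the isotypic decomposition under $Q$ as $V_g(\lambda)=\bigoplus_sU_s\otimes W_s$, so that $\KK_g(\lambda)=\bigoplus_s\End W_s$. An isometric lift of an element of $G$ has the form $\bigoplus_s1\otimes g_s$, and $g_s$ stays in a compact subset of $\PGL(W_s)$. The finite group $Q$ consists of isometries by (Q4). Its isotypic components are therefore mutually orthogonal, and so nondegenerate. This forces $|\det g_s|=1$. Thus $g_s$ stays in a compact subset of $\GL(W_s)$, and $G$ is bounded on $\EE_g(\lambda)$.
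\end{proof}

\section{Monodromy along complete curves}\label{sectioncurves}

\subsection{Statement}

Let $\LL_r$ be the direct sum of the $\KK_g(\lambda)$, over all primitive $4r$-th roots $A$ and all colorings $\lambda$ of the $n$ marked points by even colors. It is a VHS on $\cM_{g,n}(r)$.

\begin{theorem}\label{large}
If $r\geq7$, then $\LL_r$ has unbounded monodromy along every curve in $\M_{g,n}$. If $(g,n)\neq(1,1)$, then $\LL_5$ has unbounded monodromy along every curve that meets $M_{g,n}$.
\end{theorem}

\subsection{The four-holed sphere}

\begin{lemma}\label{sphere}
Let $r=5$ or $r\geq7$. For some $A$, the representation $\EE_0(2,2,2,2)$ is unbounded.
\end{lemma}

\begin{proof}
Take $q=e^{2\pi i l/r}$, where $l$ is $(r-1)/2$, $r/2-1$ or $r/2-2$ according as $r$ is odd, $0$ modulo $4$ or $2$ modulo $4$. Then $q$ is primitive and $-1<\operatorname{Re}q<0$. So the quantum dimension $d=q+1+q^{-1}$ of the color $2$ satisfies $0<|d|<1$.

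Let $a$ and $b$ be essential curves meeting twice. The possible colors of $a$ are $0$, $2$ and, if $r\geq7$, also $4$. Each occurs once, with twists $1$, $q^2$ and $q^6$. So $1$ is a simple eigenvalue of $T_a$, and likewise of $T_b$. Let $P_a$ and $P_b$ be the corresponding spectral projectors. Their images are spanned by the two planar pairings $v_a$, $v_b$ of the four points by arcs colored $2$. For the bilinear skein pairing, $\langle v_a,v_a\rangle=\langle v_b,v_b\rangle=d^2$ and $\langle v_a,v_b\rangle=d$. Since $P_a=d^{-2}\langle v_a,\cdot\rangle v_a$, and similarly for $b$, we get
\[
\Tr(P_aP_b)=d^{-2}>1.
\]
If the representation were bounded, $T_a$ and $T_b$ would preserve a positive definite Hermitian form, since their determinants have modulus $1$. Then $P_a$ and $P_b$ would be orthogonal projectors of rank one, and the trace would be at most $1$.
\end{proof}

\subsection{The one-holed torus}

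\begin{lemma}\label{torus}
Let $r\geq7$. For some $A$ and some even color $c$, the representation $\EE_1(c)$ is unbounded.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be curves meeting once. They are exchanged by a mapping class $\sigma$. The space $V=V_1(c)$ has a basis $e_i$, indexed by the color $i$ of $a$, with $c/2\leq i\leq r-2-c/2$. We have $\eps_ae_i=(-1)^ie_i$. By the fusion rules, $\eps_be_i$ is a nonzero multiple of $e_{r-2-i}$. Since $\theta_{r-2-i}/\theta_i=\eta(-1)^i$ with $\eta=(-1)^{r+1}A^{r^2}$, we get
\begin{equation}\label{conj}
T_a\eps_bT_a^{-1}=\eta\,\eps_b\eps_a .
\end{equation}
So the algebra generated by $\eps_a$ and $\eps_b$ is normalized by $T_a$ and $\sigma$, hence by all mapping classes.

Put $Z=Z_b^2$. It commutes with $T_b$, and with $\eps_a$ and $\eps_b$ by \eqref{sign}. If $i$ and $i+2$ are both in range, the coefficient of $e_{i+2}$ in $Ze_i$ is nonzero. Indeed, it is $1$ in the usual graph basis, because a Jones--Wenzl projector absorbs the smaller ones.

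\textbf{Step 1:} A representation of rank two.

We construct a $Z$-stable plane $W\subset V$, with a projective action of $\langle T_a,T_b^2\rangle$ for which $\End W$ is a subrepresentation of $\End V$. The plane contains a vector $e_m$, with $m+2$ in range. We choose $A$ so that the eigenvalue ratios of $T_a$ and $T_b^2$ on $W$ are $e^{\pm i\alpha}$ and $e^{\pm i\beta}$, with
\begin{equation}\label{angles}
\alpha>0,\qquad\beta>0,\qquad\alpha+\beta<\pi .
\end{equation}

\emph{Case of odd $r$.} Take $c=r-5$, so that $\dim V=4$. The operators $\eps_a$ and $\eps_b$ anticommute, and so generate a matrix algebra $\End U$ with $\dim U=2$. Thus $V=U\otimes W$. Mapping classes act as tensor products, and $Z$ acts on the second factor. Identify $W$ with the subspace $\{\eps_a=1\}$. It is spanned by $e_m$ and $e_{m+2}$, where $m+2=(r\pm1)/2$. The ratio $q^{m+2}$ of $T_a$ is a primitive $r$-th root of unity, which we can take to be $e^{2\pi i/r}$. As $T_b$ is conjugate to $T_a$, we get $\alpha=2\pi/r$ and $\beta=4\pi/r$. This satisfies \eqref{angles} because $r\geq7$.

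\emph{Case of even $r\neq10$.} Take $c=r-6$ and $m=r/2-1$, so that $i$ runs from $m-2$ to $m+2$. Now $\eps_a$ and $\eps_b$ commute. Let $W$ be the joint eigenspace containing $e_m$. It is spanned by $e_m$ and a combination of $e_{m-2}$ and $e_{m+2}$. The other three joint eigenspaces are lines, so $W$ is stable under all mapping classes. The ratio of $T_a$ on $W$ is $q^{m+2}=-q$. Its order $r'$ is $r$ if $4\mid r$, and $r/2$ otherwise, so $r'\geq7$. We can arrange that $\alpha=2\pi/r'$ and $\beta=4\pi/r'$.

\emph{Case $r=10$.} Take $c=2$ and $m=4$, so that $i$ runs from $1$ to $7$. Let $W$ again be the joint eigenspace containing $e_m$. Here $\eta=1$, so \eqref{conj} and its conjugate by $\sigma$ show that $T_a$ and $T_b^2$ preserve $W$. The ratio of $T_a$ on $W$ is $q^6$.

The subspace $\{\eps_a=1\}$ is the sum of $W$ and a line, while the two joint eigenspaces with $\eps_a=-1$ are planes. The line is therefore stable under $\sigma$. So $\eps_b=1$ on the line, and $\eps_b=-1$ on $W$. It follows that $\sigma W$ lies in $\{\eps_a=-1\}$. It is spanned by a combination of $e_1,e_7$ and a combination of $e_3,e_5$. On it, $T_a^2$ has ratio $(\theta_3/\theta_1)^2=q^6$. Hence $T_b^2$ has ratio $q^6$ on $W$. Taking $q^6=e^{2\pi i/5}$ gives $\alpha=\beta=2\pi/5$.

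\textbf{Step 2:} This representation is unbounded.

Let $x$ and $y$ be the images of $T_a$ and $T_b^2$ in $\PGL(W)$. The operator $Z$ preserves the eigenlines of $y$. It does not preserve the eigenline $\C e_m$ of $x$. So $x$ and $y$ lie in different maximal tori. These tori meet trivially, and they are the centralizers of $x$ and $y$, since the ratios differ from $\pm1$.

In $\PMod_{1,1}=\mathrm{SL}_2(\Z)$, the element $(T_aT_b^2)^2$ is central. Hence $(xy)^2=1$, while $xy\neq1$. If $\langle x,y\rangle$ were relatively compact, it would be conjugate into $\mathrm{SO}(3)$. A half-turn would then be a product of rotations of angles $\alpha$ and $\beta$. This requires $\alpha+\beta\geq\pi$, contrary to \eqref{angles}.
\end{proof}

\subsection{Nef divisors}

A one-dimensional stratum of $\M_{h,k}$ has a dual graph with one vertex of type $(0,4)$ or $(1,1)$, all other vertices being of type $(0,3)$. In the first case we call its closure a \emph{spherical stratum}.

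\begin{lemma}\label{nef}
Let $(h,k)\neq(1,1)$. Let $D$ be an $S_k$-invariant nef $\Q$-divisor class on $\M_{h,k}$ with positive degree on every spherical stratum. Then $D\cdot B>0$ for every curve $B$ that meets $M_{h,k}$.
\end{lemma}

\begin{proof}
\emph{Case $h,k\geq1$.} We use \cite[Theorem 0.9]{GKM}. It says that a nef divisor is big, with exceptional locus contained in the boundary, unless one of the following holds:
\begin{itemize}
\item $h\geq2$ and the divisor is pulled back along a map forgetting a point;
\item $h=1$ and the divisor is a sum of pullbacks from $\M_{1,S}$ and $\M_{1,S^c}$, for a nontrivial partition of the markings.
\end{itemize}
The exceptional locus contains every curve of degree zero, so it is enough to exclude these two cases. A spherical stratum whose four-valent vertex carries the marking $i$ is contracted by forgetting $i$. This excludes the first case. For the second, choose $i\in S$ and $j\in S^c$, and take a spherical stratum whose four-valent vertex lies on a cycle and carries both $i$ and $j$. Both projections contract it.

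\emph{Case $k=0$.} This is also contained in \cite{GKM}; we recall the argument. Write $D=a\lambda-\sum b_i\delta_i$, where $\lambda$ denotes the Hodge class. If $h=2$, use the relation $10\lambda=\delta_0+2\delta_1$ to arrange that $b_0=0$. The intersection numbers with one-dimensional strata \cite[\S2]{GKM} give
\[
b_0\geq0,\qquad 2b_0-b_i>0\quad(i\geq1),\qquad a-12b_0+b_1\geq0 .
\]
Hence $a>10b_0$. On $B$, the classes $\delta_i$ have nonnegative degree and $\lambda$ has positive degree. Moriwaki's inequality \cite{Mor} reads $(8h+4)\lambda\geq h\delta_0+\sum_{i\geq1}4i(h-i)\delta_i$ on $B$. It gives $\delta_0+2\sum_{i\geq1}\delta_i\leq10\lambda$ there. So $D\cdot B\geq(a-10b_0)\,\lambda\cdot B>0$.

\emph{Case $h=0$.} We follow \cite{KM}. Write $D=\sum_{2\leq j\leq k/2}c_jB_j$, where $B_j$ is the sum of the boundary divisors that split off $j$ points, and put $c_1=0$. Let $C_j$ be the curve obtained by moving a fixed $j$-pointed tail (a single point if $j=1$) along a line with $k-j$ fixed points. For $1\leq j\leq k/2-1$,
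\[
D\cdot C_j=(k-j)\,c_{j+1}-(k-j-2)\,c_j .
\]
The curve $C_1$ is a fiber of a forgetful map, so it degenerates to a sum of spherical strata. Thus $c_2>0$, and nefness gives $c_j>0$ for all $j\geq2$ by induction. Since $M_{0,k}$ is affine, $B$ meets the boundary. As $B$ is not contained in it, $D\cdot B>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{large}}

By Proposition~\ref{commutant}, it suffices to find, for a given curve $B$, a root $A$ and an even coloring $\lambda$ such that $\EE_g(\lambda)$ is unbounded along $B$.

We use (Q1) in the following form. Suppose that a curve factors through a gluing map $\prod_v\M_{h_v,k_v}\to\M_{h,k}$. Color the edges and legs of the graph so that every vertex has a nonzero space $V_v$. Along the curve, $\EE_h$ then contains $\bigotimes_v\End V_v$, and hence each $\End V_v$. So $\EE_h$ is unbounded along the curve as soon as one $\End V_v$ is.

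\textbf{Step 1:} Curves that meet the interior.

Let $r=5$ or $r\geq7$, take $A$ from Lemma~\ref{sphere}, and let $(h,k)\neq(1,1)$. The monodromy along a curve covering $\M_{0,4}$ has finite index in the full monodromy. Coloring all edges by $2$, we see that $\EE_h(2,\dots,2)$ is unbounded along every spherical stratum.

Let $D$ be the sum of the $S_k$-translates of the class that Lemma~\ref{griffiths} attaches to $\EE_h(2,\dots,2)$. This local system is isomorphic to its translates. So $D$ has degree zero on a curve exactly when the monodromy along it is bounded. By Lemma~\ref{nef}, $\EE_h(2,\dots,2)$ is unbounded along every curve that meets $M_{h,k}$. This proves the statement about $\LL_5$.

\textbf{Step 2:} Arbitrary curves.

Let $r\geq7$, and let $B$ be a curve in $\M_{g,n}$. After a finite cover, $B$ factors through the gluing map of the dual graph of its general member. Each induced map $B\to\M_{h_v,k_v}$ meets the interior, and for some $v$ it is nonconstant.

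If $(h_v,k_v)\neq(1,1)$, color all edges and legs by $2$ and apply Step~1.

If $(h_v,k_v)=(1,1)$, take $A$ and $c$ from Lemma~\ref{torus}. As $B$ covers $\M_{1,1}$, the local system $\EE_1(c)$ is unbounded along it. This finishes the proof when $(g,n)=(1,1)$. Otherwise $B$ factors through $\M_{1,1}\times\M_{g-1,n+1}$, and we need an even $\lambda$ with $V_{g-1}(c,\lambda)\neq0$. If $g=1$, take $\lambda=(c,0,\dots,0)$. If $g\geq2$, take $\lambda=(0,\dots,0)$ and use $V_1(c)\neq0$. \qed

\section{Proof of hyperbolicity}\label{sectionhyp}

\subsection{Statement of the main result}

\begin{theorem}\label{hyperbolic}
\leavevmode
\begin{enumerate}
\item There is a continuous distance $d$ on $\M_{g,n}$ for which the classifying map of every $7$-thick family over $\DD$ is distance decreasing. Every $7$-thick family over $\C$ is isotrivial.
\item If $(g,n)\neq(1,1)$, every $5$-thick family over $\C$ with at least one smooth fiber is isotrivial.
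\end{enumerate}
\end{theorem}

\subsection{Proof of the main result}

Let $p\in\{5,7\}$. Let $\mathcal D$ be the period domain of $\LL_p$ and $\Gamma$ its monodromy group.

\textbf{Step 1:} The fibers of the period map.

As $p$ is odd, our modular category is the product of its even part, which is the $\mathrm{SO}(3)$ theory, and of the pointed category with colors $0$ and $p-2$ (compare \cite[Theorem 1.5]{BHMV}). The pointed factor gives finite projective representations. The $\mathrm{SO}(3)$ representations at a prime, with colored points, preserve lattices over a ring of cyclotomic integers \cite{GM}. So $\EE_g(\lambda)$ and its subrepresentation $\KK_g(\lambda)$ preserve $\Z[A]$-lattices. The sum $\LL_p$ runs over all Galois conjugates, and therefore $\Gamma$ is discrete.

Point stabilizers in $\mathcal D$ are compact, so $\Gamma$ acts properly discontinuously. We obtain a holomorphic map of complex spaces
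\[
\Phi\colon\M_{g,n}\longrightarrow\Gamma\backslash\mathcal D .
\]
Its fibers are projective. If a point is not isolated in its fiber, there is a curve through it along which the period map is constant. Lemma~\ref{griffiths} and Theorem~\ref{large} now show that $\Phi$ has finite fibers when $p=7$. When $p=5$ and $(g,n)\neq(1,1)$, they show that each point of $M_{g,n}$ is isolated in its fiber.

\textbf{Step 2:} A Schwarz lemma for thick families.

By \cite[\S9]{GS}, $\mathcal D$ has an invariant Hermitian metric whose holomorphic sectional curvature is at most $-1$ in horizontal directions. Pulling it back by local period maps gives a smooth semipositive Hermitian form $\omega$ on the charts of $\cM_{g,n}(p)$, invariant under the chart groups.

Consider a $p$-thick family over $\DD$. Let $\Sigma\subset\DD$ be the closed discrete set over which some node has finite thickness. Near $z_0\in\DD$, the family is given by holomorphic functions $t_i=\varphi_i(z)$ and $w=w(z)$. Off $\Sigma$, it lifts locally to the chart by $s_i=\varphi_i^{1/p}$, with $s_i=0$ if $\varphi_i=0$. Two lifts differ by the chart group. So $\omega$ pulls back to a well-defined form $u\,|dz|^2$ on $\DD\setminus\Sigma$. If $\varphi_i$ has finite order $m_i$ at $z_0$, then
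\[
|s_i'(z)|=O\bigl(|z-z_0|^{m_i/p-1}\bigr).
\]
This is bounded because $m_i\geq p$. Thus $u$ is locally bounded on $\DD$, whether or not $p$ divides $m_i$.

Suppose that $u$ is not identically zero. The curvature bound says that $\log u$ is subharmonic on $\DD\setminus\Sigma$, with $\Delta\log u\geq2u$ as distributions. Being locally bounded above, $\log u$ extends to a subharmonic function on $\DD$. The inequality persists, since $\Sigma$ has area zero. The Ahlfors--Schwarz lemma for subharmonic densities \cite[Lemma 3.2]{Dem} gives
\begin{equation}\label{schwarz}
u(z)\leq\frac{4}{(1-|z|^2)^2}.
\end{equation}

For a $p$-thick family over $\C$, with classifying map $f$, we apply \eqref{schwarz} to larger and larger discs and get $u=0$. Hence $\Phi\circ f$ is constant. Since $f(\C)$ is connected, Step~1 gives both statements about isotriviality.

\textbf{Step 3:} The distance.

Let $p=7$. Define $d(x,y)$ as the infimum of the $\omega$-lengths of the paths from $x$ to $y$ that lift locally to piecewise smooth paths in the charts. This is a continuous pseudodistance on $\M_{g,n}$.

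Let $x\neq y$. Take a chart centered at $x$, with local period map $\phi$. By Step~1, there is a small closed invariant ball $U$ about $0$ whose image misses $y$, and such that $\phi(0)\notin\phi(\partial U)$. Every path from $x$ to $y$ has an initial segment that lifts to a path from $0$ to $\partial U$. Its length is at least the distance in $\mathcal D$ from $\phi(0)$ to the compact set $\phi(\partial U)$. So $d(x,y)>0$.

Finally, integrating \eqref{schwarz} along paths that avoid $\Sigma$ shows that the classifying map is distance decreasing between points of $\DD\setminus\Sigma$. By continuity, the same holds on $\DD$. \qed

\subsection{Sharpness and consequences}

\begin{corollary}\label{sharp}
Let $g\geq1$. There is a non-isotrivial $6$-thick family of stable curves of type $(g,n)$ over $\C$. The stack $\cM_{g,n}(r)$ is Kobayashi hyperbolic if and only if $r\geq7$.
\end{corollary}

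\begin{proof}
For $r\geq7$, a disc in $\cM_{g,n}(r)$ gives a $7$-thick family. So the Kobayashi pseudodistance is at least $d$.

For $r\leq6$, choose a multiple $N\in\{3,4,5,6\}$ of $r$. The modular curve $X(N)$ has genus at most $1$. It carries a non-isotrivial family of stable one-pointed curves of genus $1$, whose nodes have thickness $N$. Pull it back along a nonconstant map $\C\to X(N)$. If $(g,n)\neq(1,1)$, attach a fixed smooth curve of type $(g-1,n+1)$ at the marked point. All finite thicknesses are multiples of $N$. Since line bundles on $\C$ are trivial, the family lifts to $\cM_{g,n}(r)$, which is therefore not hyperbolic. The case $N=6$ gives the first assertion.
\end{proof}

\begin{corollary}
The classifying map of a $7$-thick family over the punctured disc extends to a holomorphic map $\DD\to\M_{g,n}$.
\end{corollary}

\begin{proof}
Passing to the universal cover, the map is distance decreasing from the hyperbolic metric of the punctured disc to $d$. The distance $d$ induces the topology of the compact space $\M_{g,n}$. By Kwack's theorem \cite{Kwa}, such a holomorphic map extends across the puncture.
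\end{proof}

\section{Universal covers}\label{sectionstein}

\begin{theorem}\label{stein}
For every $r\geq7$ and every $(g,n)$, the complex space underlying the universal cover of $\cM_{g,n}(r)$ is Stein.
\end{theorem}

This follows from Theorem~\ref{large} and the next lemma, applied to $\LL_r$.

\begin{lemma}\label{criterion}
Let $\mathcal X$ be a connected smooth proper Deligne--Mumford stack with projective coarse space $X$. Suppose that a semisimple representation $\rho\colon\pi_1(\mathcal X)\to\GL_N(\C)$ has infinite monodromy along every curve in $X$. Then the coarse space $\widetilde X$ of the universal cover of $\mathcal X$ is Stein.
\end{lemma}

\begin{proof}
The hypotheses and the universal cover are unchanged by a finite \'etale cover. By Selberg's lemma, we may thus assume that $\rho$ has torsion-free image. Then the isotropy groups act trivially, and the local system descends to the normal projective variety $X$.

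Let $X'\to X$ be the cover defined by the intersection of the kernels of all semisimple representations $\pi_1(X)\to\GL_N(\C)$. It is holomorphically convex. This is Eyssidieux's theorem \cite{Eys} for smooth projective varieties, extended to normal ones in \cite{DYK}. A compact analytic subset of $X'$ is finite over $X$, hence projective. If it had positive dimension, it would contain a curve, along which $\rho$ is trivial. This is excluded, so $X'$ is Stein.

Each point of $X'$ has a neighborhood $U/G$, with $U$ a ball and $G$ finite, whose preimage in $\widetilde X$ is a disjoint union of spaces $U/G'$ with $G'\subset G$. So $\widetilde X\to X'$ is a ramified covering. By Le Barz's theorem \cite{LB}, such a covering of a Stein space is Stein, even if it has infinitely many sheets.
\end{proof}

The construction of \cite{BK} starts from a smooth fibered surface with nodal fibers, and makes a base change ramified to order $r$ over the critical values. Each node then has the equation $xy=t^r$. The resulting surface is a smooth orbifold, with charts $x=u^r$, $y=v^r$, $t=uv$. Its orbifold fundamental group is the fundamental group of its smooth locus.

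\begin{corollary}\label{BKcor}
Let $S\to B$ be a non-isotrivial family of stable curves of genus $g\geq2$ over a smooth projective curve. Suppose that all nodes have the same finite thickness $r\geq7$, and let $\mathcal S$ be the associated orbifold. Then every curve in $S$, in particular every component of a fiber, has infinite image in $\pi_1(\mathcal S)$. The complex space underlying the universal cover of $\mathcal S$ is Stein.
\end{corollary}

\begin{proof}
The classifying map $S\to\M_{g,1}$ is finite. In the charts of $\mathcal S$, each local equation of a boundary branch pulls back to a unit times $u^r$, $v^r$ or $t^r$. So the map lifts locally to $\cM_{g,1}(r)$. The lifts are unique up to unique isomorphism, because the general fiber is smooth, and hence they glue. The pullback of $\LL_r$ is a VHS, so it is semisimple. By Theorem~\ref{large}, it is unbounded along every curve in $S$. Lemma~\ref{criterion} applies.
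\end{proof}

\end{document}
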